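# An explicit bound in the McKernan–Shokurov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an $\epsilon$-lc Fano fibration of relative dimension $d$, we show that the fibres over codimension one points have multiplicities at most $(C_d/\epsilon)^{2^d}$, where $C_d=2^{2^{3d^2+2}}$. We prove the corresponding bound for the singularities of the base. The exponent is optimal. The proof uses neither boundedness of Fano varieties nor boundedness of complements.

## 1. Introduction

Varieties are quasi-projective over $\mathbb C$, and $0<\epsilon\le 1$. We write $A_B(E)$ for the log discrepancy of a prime divisor $E$ over a pair $(X,B)$.

Let $f\colon X\to Z$ be dominant and let $P$ be a prime divisor over $Z$. We say that $E$ *lies over* $P$ if $\operatorname{ord}_E|_{\mathbb C(Z)}=m_E\operatorname{ord}_P$ with $m_E\ge1$. Put
$$\tau_B(P)=\inf\{A_B(E)/m_E : E\text{ lies over }P\}.$$
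This is the log canonical threshold of the fibre over the generic point of $P$. So $1-\tau_B(P)$ is the coefficient of $P$ in the discriminant b-divisor.

### Previous results

Prokhorov [Pr, Theorem A] studied extremal contractions of $\epsilon$-log terminal threefolds onto curves and surfaces. For *exceptional* contractions he bounded the multiplicity of the fibre, respectively the singularity of the base, in terms of $\epsilon$. His bounds are not explicit.

McKernan and Shokurov conjectured that $\tau_B(P)\ge\delta(d,\epsilon)>0$ for all $\epsilon$-lc Fano type fibrations of relative dimension $d$. The best results I know are these.

- Birkar [B3] proved the conjecture, and Birkar–Chen [BC] weakened the hypothesis to one on vertical divisors. Their $\delta$ is not explicit. Finding an explicit $\delta$ is stated as an open problem in [B3, §1].
- Explicit bounds are known for $d=1$, where $\delta=\epsilon^2/2$ works (Han–Jiang–Luo [HJL] for $\epsilon=1$, Chen [C1] in general), and for toric fibrations [C2]. Mori–Prokhorov [MP] bounded the multiplicity of a multiple fibre of a terminal del Pezzo fibration by $6$.
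- Building on Jiao's projection method [J], Bie–Du–Yu [BDY] obtained relative discrepancy estimates of order $\epsilon^{2^d}$, and volume bounds with the optimal exponent. Their constants come from the Borisov–Alexeev–Borisov (BAB) theorem [B1, B2] and are not explicit.

### Results

Put
$$C_d=2^{2^{3d^2+2}},\qquad \delta(d,\epsilon)=(\epsilon/C_d)^{2^d}.$$

**Theorem 1.** *Let $f\colon X\to Z$ be a contraction with $\dim Z\ge 1$ and relative dimension $d\ge1$, with $X$ of Fano type over $Z$. Let $(X,B)$ be an lc pair with $-(K_X+B)$ nef over $Z$, and let $P$ be a prime divisor over $Z$. If $A_B(E)\ge\epsilon$ for every $E$ lying over $P$, then*
$$\tau_B(P)\ge\delta(d,\epsilon).$$
*For $d=2$ one has $\tau_B(P)\ge \epsilon^4/(2\cdot10^{16})$.*

**Corollary 2.** *Let $X\to Z$ be a contraction of relative dimension $d\ge 1$, with $X$ $\epsilon$-lc and $-K_X$ ample over $Z$. Every component of a fibre over a codimension one point has multiplicity at most $(C_d/\epsilon)^{2^d}$. If $K_Z$ is $\mathbb Q$-Cartier, then $Z$ is $\delta(d,\epsilon)$-lc.*

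In particular, in Prokhorov's Theorem A one can take $\mathcal A(\epsilon)=2\cdot10^{16}\epsilon^{-4}$, with no assumption of exceptionality, extremality or $\mathbb Q$-factoriality. His finiteness statement for the base fails without exceptionality, as $\mathbb P^1\times(\text{Du Val germ})$ shows. The $\delta$-lc property is its general substitute.

**Corollary 3.** *Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $d$, with $B$ a $\mathbb Q$-divisor and $-(K_X+B)$ nef and big. Then $(X,B+\delta(d,\epsilon)D)$ is lc for every effective $D\sim_{\mathbb Q}-(K_X+B)$, and $\operatorname{vol}(-K_X-B)\le (d/\delta(d,\epsilon))^d$.*

**What is new** is that the bounds are explicit in every dimension, which solves the problem in [B3]. In view of [BDY], I do not claim the exponent $2^d$ as new. It is optimal in Theorem 1 and Corollary 2 (§7). The constant $C_d$ and the exponents in Corollary 3 are not optimised.

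There are two main steps. Theorem 3.2 bounds $\tau$ using only the dimension of one space of sections on the general fibre. Like [J, BDY], it lowers the dimension by one at a time, but it uses a vanishing theorem and needs no finite morphism to projective space. Theorem 5.1 then bounds this dimension explicitly for the fibres of terminal Mori fibre spaces, and so replaces BAB.

## 2. Conventions and standard tools

Terminology follows [KM]. In a *sub-pair* the divisor may have negative coefficients. We put $A(c\operatorname{ord}_E)=cA(E)$ for rational $c>0$. We often omit pull-backs from the notation.

**(T1)** The restriction of a divisorial valuation to a subfield containing $\mathbb C$ is trivial or divisorial. Under crepant pull-back by a generically finite morphism, a valuation and its restriction have the same log discrepancy [KM, proof of 5.20].

Suppose $f\colon W\to Z$ is a morphism of smooth varieties, $P\subset Z$, the support of $\Delta$ together with $f^*P$ is snc, and $\Delta$ has coefficients $<1$. Then, among the $E$ lying over $P$, both $A_\Delta(E)$ and $A_\Delta(E)/m_E$ attain their minima on components of $f^*P$.

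**(T2) Kawamata–Viehweg vanishing.** Let $W$ be smooth and $f\colon W\to Z$ projective. If $N$ is an $f$-nef and $f$-big $\mathbb Q$-divisor with snc fractional part, then $R^jf_*\mathcal O(K_W+\lceil N\rceil)=0$ for $j>0$.

**(T3) Canonical bundle formula** [Ka], [A, Theorem 0.2]. Let $g\colon S\to V$ be a contraction and $(S,\Gamma)$ a sub-pair, klt over the generic point of $V$, with $K_S+\Gamma\sim_{\mathbb Q}g^*D$. Assume that $g_*\mathcal O(\lceil-\Gamma\rceil)$, computed on a log resolution, has rank one. This is automatic if $\Gamma\ge0$. On a model $V'\to V$ put
$$\Theta_{V'}=\sum_P(1-\tau_\Gamma(P))P,\qquad M_{V'}=D-K_{V'}-\Theta_{V'}.$$
On all sufficiently high smooth models, $M_{V'}$ is nef and $A_{\Theta_{V'}}=\tau_\Gamma$. If $\Gamma\ge 0$, then $\Theta_V\ge0$.

**(T4)** A klt pair has a crepant $\mathbb Q$-factorial terminal model. If its canonical divisor is not pseudo-effective over the base, an MMP ends with a Mori fibre space [BCHM, 1.4.3, 1.3.3].

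## 3. Fibres with few sections

We work in the following setting.

> $(*)$ $f\colon W\to Z$ is projective and surjective, $W$ is smooth, $\Delta$ is a $\mathbb Q$-divisor with snc support and coefficients $<1$, possibly negative, and $-(K_W+\Delta)$ is nef and big over $Z$.

Crepant pull-back to a higher log resolution preserves $(*)$. For $H$ Cartier it does not increase the rank of $f_*\mathcal O(\lceil-\Delta\rceil+H)$, because sections push forward.

**Proposition 3.1.** *Assume $(*)$, with $Z$ a smooth curve and $f$ a contraction. Let $z\in Z$ satisfy $\tau:=\tau_\Delta(z)\le1$, and let $h$ be the rank of $f_*\mathcal O(\lceil-\Delta\rceil)$. Let $x\colon W\to\mathbb P^1$ be transcendental over $\mathbb C(Z)$. Then, for the morphism $(f,x)$, some prime divisor $C$ over $Z\times\mathbb P^1$ lying over $z$ satisfies*
$$\tau_\Delta(C)\le 2h\sqrt\tau .$$

*Proof.* Let $K=\mathbb C(Z)$ and let $t$ be a uniformiser at $z$. Put $K_n=K(t^{1/n})$ and $K_\infty=\bigcup K_n$, so that $\operatorname{Gal}(K_\infty/K)\cong\widehat{\mathbb Z}$. Let $\mathcal V$ be the set of valuations $v$ of the field $\mathbb C(W)\otimes_KK_\infty$ that extend $\operatorname{ord}_z$ and are divisorial on $\mathbb C(W)$. Put $A(v)=A_\Delta(v|_{\mathbb C(W)})$. This function is Galois invariant and has minimum $\tau$.

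For $c\in K_\infty$ and $\rho\in\mathbb Q$, define the Gauss valuation of $K_\infty(x)$ by
$$w_{c,\rho}\Big(\sum a_j(x-c)^j\Big)=\min_j(\operatorname{ord}a_j+j\rho).$$
It is characterised by the property that $(x-c)/t^\rho$ is a unit with nonconstant residue. We have $w_{c,\rho}=w_{c',\rho}$ if and only if $\operatorname{ord}(c-c')\ge\rho$.

Every $v\in\mathcal V$ restricts to some $w_{c,\rho}$. Indeed, its restriction is residually transcendental by (T1), such valuations are Gauss valuations over $\overline K$, and $K_\infty$ is dense in $\overline K$ by Puiseux's theorem.

**Step 1: a counting principle.** By a *model* we mean a resolution $W'$ of the base change of $W$ to the local ring $R\subset K_n$ over $z$, for some $n$, such that the crepant divisor $\Delta'$ and the central fibre together have snc support. We can choose a model on which finitely many given elements of $\mathcal V$ are components of the central fibre, and finitely many given functions are morphisms to $\mathbb P^1$. For a component $E$ of the central fibre, put $v_E=\operatorname{ord}_E/\operatorname{ord}_E(t)$. Define
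$$\mathcal J=\mathcal O_{W'}(\lceil-\Delta'-\tau\operatorname{div}t\rceil),\qquad\mathcal Q=\mathcal J[1/t]/\mathcal J.$$

By (T2), $H^1(\mathcal J)=0$. The $R$-module $H^0(\mathcal J)$ is free of rank at most $h$. Hence $H^0(\mathcal Q)$ is a sum of at most $h$ copies of $K_n/R$, and so
$$\text{every finitely generated submodule of }H^0(\mathcal Q)\text{ is generated by }h\text{ elements.}\tag{1}$$

The coefficients of $\Delta'$ are $<1$, so $\mathcal O[1/t]\subset\mathcal J[1/t]$. The image in $\mathcal Q$ of a local section $\varphi$ of $\mathcal O[1/t]$ is supported exactly on the components $E$ with
$$A(v_E)+v_E(\varphi)\le\tau.\tag{2}$$
Suppose an open and closed part of this support is proper over $\mathbb C$. Restricting to that part and extending by zero gives a global section of $\mathcal Q$.

Take $\varphi=1$, and let $\Sigma$ be the union of the components with $A(v_E)=\tau$. The connected components of $\Sigma$ give nonzero sections with disjoint supports. By (1), $\Sigma$ has at most $h$ connected components.

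**Step 2: a minimiser defined over a small extension.** Among the restrictions to $K_\infty(x)$ of the $v$ with $A(v)=\tau$, choose $w_{c,\rho}$ with the smallest Galois orbit. Write the orbit as $w_{c_1,\rho},\dots,w_{c_l,\rho}$. We claim that $l\le h$.

We may assume $l>1$. Put $\rho'=\max_{j\ne k}\operatorname{ord}(c_j-c_k)<\rho$. The valuations $w_{c_k,\rho'}$ form an orbit with fewer than $l$ elements, so none of them is the restriction of a minimiser.

Take a model on which each $y_k=(x-c_k)/t^{\rho'}$ is a morphism, and which has components $E_k\subset\Sigma$ inducing $w_{c_k,\rho}$. Each $y_k$ is constant on every irreducible component of $\Sigma$, hence on every connected component. It vanishes on $E_k$ and does not vanish on $E_j$ for $j\ne k$. So the $E_k$ lie in distinct connected components, and $l\le h$.

The stabiliser of $w_{c,\rho}$ is $\operatorname{Gal}(K_\infty/K_l)$. Replacing $c$ by the average of its conjugates over $K_l$, we may assume $c\in K_l$.

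**Step 3: a Lipschitz estimate.** Let $\rho_1\in\mathbb Q$ and $\eta=|\rho-\rho_1|$. We claim that
$$\inf\{A(v):v\in\mathcal V\text{ restricts to }w_{c,\rho_1}\}\le\tau+h\eta.\tag{3}$$

Suppose not. Then $\eta>0$. Put $y_0=((x-c)/t^\rho)^{\pm1}$ and $y_1=((x-c)/t^{\rho_1})^{\pm1}$, with the common sign chosen so that $y_1=t^\eta y_0$. Take a model on which $y_0,y_1$ are morphisms, with a component $E_0\subset\Sigma$ inducing $w_{c,\rho}$.

For $0\le j\le h$, the function $y_0^j=t^{-j\eta}y_1^j$ is a section of $\mathcal O[1/t]$ on $\{y_1\neq\infty\}$. If $y_1$ is nonconstant on a component $E$, then the failure of (3) gives
$$A(v_E)+v_E(y_0^j)>\tau+h\eta-j\eta\ge\tau.$$
By (2), $y_1$ is therefore constant on each component of the support of $y_0^j$ in $\mathcal Q$. So the part of the support where $y_1=0$ is open, closed and proper. It contains $E_0$. Let $\sigma_j\in H^0(\mathcal Q)$ be the resulting section.

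Suppose $a_0,\dots,a_h\in R$ are not all in the maximal ideal. Since $y_0$ is nonconstant on $E_0$, we have $v_{E_0}(\sum a_jy_0^j)=0$. By (2), $\sum a_j\sigma_j\ne0$. So the module generated by $\sigma_0,\dots,\sigma_h$ needs $h+1$ generators. This contradicts (1) and proves (3).

**Step 4: approximation.** By Dirichlet's theorem there are integers $p$ and $1\le q\le\tau^{-1/2}$ with $|ql\rho-p|\le\tau^{1/2}$. Put $\rho_1=p/(ql)$. Since $c\in K_l$, the valuation $ql\,w_{c,\rho_1}$ takes integer values on $K(x)$. It is therefore a positive integer multiple of some $\operatorname{ord}_C$ there. By (3),
$$\tau_\Delta(C)\le ql(\tau+h|\rho-\rho_1|)\le2h\sqrt\tau.\qquad\square$$

**Theorem 3.2.** *Assume $(*)$ and put $d=\dim W-\dim Z$. Let $x_1,\dots,x_d\colon W\to\mathbb P^1$ be algebraically independent over $\mathbb C(Z)$, and put $H=\sum x_j^*\mathcal O(1)$. Suppose that $f_*\mathcal O(\lceil-\Delta\rceil+H)$ has rank at most $N$. If $A_\Delta(E)\ge\epsilon$ for all $E$ lying over a prime divisor $P$ over $Z$, then*
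$$\tau_\Delta(P)\ge 4N^2\Big(\frac{\epsilon}{4N^3}\Big)^{2^d}.$$

*Proof.* Call the right side $\phi_d(N)$. It is at most $1$. If $d=0$, then $m_E\le\deg f\le N$, and $\phi_0(N)=\epsilon/N$. Let $d>0$ and use induction.

Pass to smooth models on which $P$ is a divisor and $\Delta$, $f^*P$ together have snc support. Replace $Z$ by a general complete intersection curve, $W$ by its preimage, and $P$ by a point $z$ where the curve meets $P$. By Bertini's theorem and (T1), this preserves the hypotheses and the number $\tau=\tau_\Delta(P)$.

Suppose the finite part of the Stein factorisation of $f$ has degree $e$. Passing to it divides the rank by $e$, and divides each $m_E$ by at most $e$. Since $\phi_d(N/e)\ge e\phi_d(N)$, we may assume that $f$ is a contraction. We may also assume $\tau\le1$.

Let $F$ be a general fibre of $f$, let $G$ be a general fibre of $x_1|_F$, and put $H'=\sum_{j\ge2}x_j^*\mathcal O(1)$. By (T2), $H^1(F,\lceil-\Delta\rceil+H')=0$. Hence
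$$h^0(G,\lceil-\Delta\rceil+H')\le h^0(F,\lceil-\Delta\rceil+H)\le N.$$
So the induction hypothesis applies to $(f,x_1)\colon W\to Z\times\mathbb P^1$ and the divisor $C$ of Proposition 3.1. It gives $\phi_{d-1}(N)\le2N\sqrt\tau$, which is the assertion. $\square$

## 4. From fibres to thresholds of divisors

**Lemma 4.1.** *Let $(V,\Theta)$ be a projective sub-pair with all log discrepancies at least $\epsilon$, and let $D\ge0$ be a semiample $\mathbb Q$-divisor. There is an effective $\mathcal D\sim_{\mathbb Q}D\times\mathbb A^1$ such that the sub-pair $(V\times\mathbb A^1,\Theta\times\mathbb A^1+\mathcal D)$ has these properties:*

1. *it is klt;*
2. *divisors lying over $0\in\mathbb A^1$ have log discrepancy at least $\epsilon$;*
3. *$\tau(0)\operatorname{ord}_E(D)\le A_\Theta(E)$ for every prime divisor $E$ over $V$.*

*Proof.* Let $t$ be the coordinate on $\mathbb A^1$. Choose $k\ge2$ with $kD$ Cartier and base point free. Let $k\mathcal D$ be a general member of the system spanned by the equation of $kD$ and by $t^kH^0(V,kD)$. Its base ideal is $\mathfrak a=(\mathcal O(-kD),t^k)$.

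Let $F\neq V\times0$ lie over $0$. Computing on the product of a log resolution of $(V,\Theta)$ with $\mathbb A^1$ gives $A_{\Theta\times\mathbb A^1}(F)\ge\operatorname{ord}_F(t)+\epsilon$. Hence
$$A_{\Theta\times\mathbb A^1}(F)-\tfrac1k\operatorname{ord}_F(\mathfrak a)\ge\epsilon.$$
For $F=V\times0$ the left side equals $1$. On a log resolution of all the data, the free part of $\mathcal D$ is transversal and has coefficient $1/k$. This gives property 1 and, by (T1), property 2.

For property 3, assume $b=\operatorname{ord}_E(D)>0$. Take the monomial valuation at the generic point of $E\times0$ with weight $1$ on $E$ and weight $b$ on $t$. Its log discrepancy is at most $A_\Theta(E)+b-b$. $\square$

**Corollary 4.2.** *Let $V$ be smooth and projective of dimension $i$. Let $\Delta\le0$ have snc support, with $-(K_V+\Delta)$ nef and big. Let $H$ be the pull-back of $\mathcal O(1,\dots,1)$ by a generically finite morphism $V\to(\mathbb P^1)^i$, and suppose $h^0(\lceil-\Delta\rceil+2H)\le N$. Then*
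$$\operatorname{ord}_E(D)\le(4N^3)^{2^i}A_\Delta(E)$$
*for every effective $D\sim_{\mathbb Q}H$ and every prime divisor $E$ over $V$.*

*Proof.* Given $E$, choose a general $H_0\in|H|$, so that $\operatorname{ord}_EH_0=0$. Apply Lemma 4.1 with $\Theta=\Delta-H_0$ and $\epsilon=1$. The log canonical divisor of the resulting sub-pair is $\mathbb Q$-linearly equivalent to the pull-back of $K_V+\Delta$. On a general fibre the round-up of minus its boundary is $\lceil-\Delta\rceil+H_0$. Theorem 3.2, applied on a log resolution, gives $\tau(0)\ge(4N^3)^{-2^i}$. $\square$

## 5. Canonical Fano varieties of Picard number one

**Theorem 5.1.** *Let $K$ be a field with $\overline K\cong\mathbb C$. Let $X_0$ be a projective $K$-variety of dimension $d\geq 1$ on which every nonzero effective Weil divisor is $\mathbb Q$-Cartier and ample. Assume that $X=X_0\otimes\overline K$ is a Fano variety with canonical singularities. Then there is $m\ge1$ such that $|-mK_X|$ defines a generically finite map and*
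$$h^0(X,-dmK_X)\le N_d:=2^{2^{3d^2}}.$$

No bound on $m$ itself is asserted or needed.

### 5.1. An adjunction lemma

The following is a form of standard subadjunction arguments; compare [Ka] and [B1, §3].

**Lemma 5.2.** *Let $(U,D)$ be a projective pair with $D\geq0$, and $\nu\colon Y\to U$ a log resolution. Write $K_Y+S+\Gamma=\nu^*(K_U+D)$, where $S$ is a prime divisor not in $\Gamma$. Let $\Xi$ be the union of the images of the components of $\Gamma$ of coefficient $\ge1$.*

*Suppose $\nu|_S$ factors as $S\xrightarrow{g}V\xrightarrow{\pi}U$, with $V$ smooth, $g$ surjective, $\pi$ birational onto its image, and $\pi(V)\not\subset\Xi$. Put $\Gamma_S=\Gamma|_S$, and put $\theta_P=1-\tau_{\Gamma_S}(P)$ for prime divisors $P\subset V$.*

*(a) $g$ is a contraction, and $g_*\mathcal O_S(\lceil-\Gamma_S\rceil)$ has rank one.*

*(b) If $\pi$ does not contract $P$, then $\theta_P\ge0$. If moreover $\pi(P)\subset\Xi$, then $\theta_P\ge1$.*

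*(c) If all coefficients of $\Gamma_S$ are $<1$, then $\pi(V)\cap\Xi=\emptyset$.*

*Proof.* Since $D\ge0$, the sheaf $\mathcal I=\nu_*\mathcal O_Y(\lceil-\Gamma\rceil)$ is an ideal of $\mathcal O_U$. It vanishes on $\Xi$. By (T2), $R^1\nu_*\mathcal O_Y(\lceil-\Gamma\rceil-S)=0$, so restriction of functions
$$\mathcal I\to\nu_*\mathcal O_S(\lceil-\Gamma_S\rceil)$$
is surjective. The components of $\Gamma_S$ that dominate $V$ have coefficient $<1$, so surjectivity at the generic point of $\pi(V)$ gives (a). For (c), lift the function $1$.

For (b), let $p$ be the generic point of $\pi(P)$. Its preimages in $V$ are the generic points of finitely many prime divisors $P_j$. Choose $\varphi\in\mathbb C(V)$ with $\operatorname{ord}_{P_j}\varphi=\lfloor\theta_{P_j}\rfloor$ for all $j$.

Suppose a prime divisor of $S$ lies over $P_j$ with multiplicity $e$, and has coefficient $\gamma$ in $\Gamma_S$. Then $\gamma+(1-\theta_{P_j})e\le1$, so $e\lfloor\theta_{P_j}\rfloor-\gamma>-1$. Thus $g^*\varphi$ is a section of $\mathcal O_S(\lceil-\Gamma_S\rceil)$ over $p$, and $\varphi$ is the restriction of an element of $\mathcal I_p$. So $\varphi$ is regular along $P$, and it vanishes along $P$ if $p\in\Xi$. $\square$

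### 5.2. Base loci at a very general point

Put $L=-K_X$, and let $\sigma$ be its Seshadri constant at a very general point $x$. By Miyaoka–Mori [MM], there is a curve through $x$ of $L$-degree at most $2d$. So $\sigma\le2d$. Put
$$m=\lfloor(d+1)/\sigma\rfloor+1,\qquad\Lambda=mL.$$
The Seshadri constant of $\Lambda$ at $x$ lies in $(d+1,4d]$. By Kawamata–Viehweg vanishing on the blow-up of $x$, which is klt, both $|mL|$ and $|(m+1)L|$ separate $1$-jets at $x$. In particular $|\Lambda|$ defines a generically finite map.

For integers $r,k\ge1$ with $k\Lambda$ Cartier, put
$$S_k(x,r)=\{s\in H^0(X,k\Lambda):\operatorname{mult}_xs\ge kr\}.$$
Let $B(x,r)$ be the common zero locus of these spaces over all $k$. It increases with $r$.

Performing this construction at the generic point of $X$ and taking the closure gives $\mathcal B(r)\subset X\times X$, whose fibre over a very general $x$ is $B(x,r)$. Let $e(r)$ be the dimension of $B(x,r)$ at $x$. If $r>4d$, then $e(r)\ge1$, because some curve $C$ through $x$ has $\Lambda\cdot C<r\operatorname{mult}_xC$.

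We recall the differentiation lemma of Ein–Küchle–Lazarsfeld [EKL].

**Lemma 5.3.** *Let $\mathcal Y$ be a component of $\mathcal B(r)$ containing the diagonal, let $r'>r$, and let $x$ be very general. Every $s\in S_k(x,r')$ has multiplicity at least $k(r'-r)$ at each smooth point of $X$ in $\mathcal Y_x$.*

*Proof.* Extend $s$ to a family $s(u,\cdot)\in S_k(u,r')$ for $u$ near $x$. Its derivatives in $u$ of order at most $k(r'-r)$ belong to $S_k(u,r)$, so they vanish on $\mathcal Y$. The second projection $\mathcal Y\to X$ is dominant. Hence, at a general point of $\mathcal Y$, the $u$-directions span the normal space of $\mathcal Y$. So the family has multiplicity at least $k(r'-r)$ along $\mathcal Y$. Now restrict to $u=x$. $\square$

**Proposition 5.4.** *Put $b=d^22^{d+1}$. If $r\ge2^{4d}$ and $e(r)<d$, then $e(r^b)>e(r)$.*

*Proof of Theorem 5.1, given Proposition 5.4.* Put $r=2^{4db^{d-1}}$. Then $e(r)=d$, so all $S_k(x,r)$ are zero. Every member of $|d\Lambda|$ thus has multiplicity less than $dr$ at $x$. Hence
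$$h^0(d\Lambda)\le(dr)^d\le r^{2d}=2^{8d^2b^{d-1}}.$$
Since $4d^2\le b\le2^{3d-1}$, the last exponent is at most $2b^d\le2^{3d^2}$. $\square$

### 5.3. Proof of Proposition 5.4

Put $r'=r^b\ge2r$, and suppose that $e(r)=e(r')=i$ with $1\le i\le d-1$. We construct a rational fibration on $X$. The hypothesis on $X_0$ forces two very general fibres to meet, and Corollary 4.2 will force them to be disjoint.

That such a gap produces a fibration is an idea of Nakamaye and Hwang–Keum; see [HK, AI]. The use of adjunction on a covering family of centres follows [B1, §4].

**Step 1: the fibration.** Let $\mathcal Y$ be a component of $\mathcal B(r)$ of dimension $d+i$ containing the diagonal. Since $e(r')=i$, it is also a component of $\mathcal B(r')$.

Let $(x,y)\in\mathcal Y$ be very general. Both $x$ and $y$ are then very general in $X$. Lemma 5.3 gives $S_k(x,r')\subset S_k(y,r)$, so $B(y,r)\subset B(x,r')$. Near $y$, the set $B(x,r')$ equals $\mathcal Y_x$ and is smooth of dimension $i$. Therefore $B(y,r)$ has a unique component $V_y$ through $y$, namely the component of $\mathcal Y_x$ through $y$.

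It follows that $V_y=V_x$ for very general $x$ and very general $y\in V_x$. So $x\mapsto[V_x]$ defines a rational map to the Chow variety whose very general fibres are the $V_x$. Let $T$ be a smooth projective model of its image.

Choose ratios $\xi_1,\dots,\xi_i$ of sections of $\Lambda$ that are algebraically independent over $\mathbb C(T)$. Choose a log resolution $\pi\colon W\to X$ on which $\psi\colon W\to T$ and the $\xi_j$ are morphisms. Write $K_W+\Delta=\pi^*K_X$. Then $\Delta\le0$, because $X$ is canonical. Put $H_j=\xi_j^*\mathcal O(1)$ and $H=\sum H_j$. Each $\pi^*\Lambda-H_j$ is $\mathbb Q$-linearly equivalent to an effective divisor.

**Step 2: the degree of the fibres.** We claim that
$$n:=\Lambda^i\cdot V_x\le2^dr^i.\tag{4}$$
For sufficiently divisible $k$, the variety $V_x$ is a component of the base locus of $S_k(x,2r)$. By Lemma 5.3, every member has multiplicity at least $kr$ along it. Let $P_k$ be the moving part of this system on a resolution.

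Intersect $d-i$ general members with $i$ general members of a very ample multiple of $\Lambda$. Bézout's inequality for the isolated intersection points gives
$$P_k^{d-i}\cdot\Lambda^i+(kr)^{d-i}n\le k^{d-i}\Lambda^d.$$
Also $P_k^d\le k^iP_k^{d-i}\cdot\Lambda^i$. So $P_k^d/k^d\le\Lambda^d-r^{d-i}n$.

On the other hand, $\limsup P_k^d/k^d\ge\Lambda^d-(2r)^d$. This is trivial if the right side is not positive. Otherwise it follows by counting conditions at $x$, since the volume of a big divisor is the limit of its normalised moving self-intersections [L, 11.4.11]. The two inequalities give (4).

**Step 3: two very general fibres meet.** The group $\operatorname{Gal}(\overline K/K)$ preserves $L$, so it permutes the loci $B(x,r)$. It therefore preserves the subfield $\mathbb C(T)\subset\mathbb C(X)$. Taking elementary symmetric functions of a finite orbit, we find a nonconstant $\varphi\in\mathbb C(T)$ defined over $K$. By hypothesis its polar divisor $\Phi$ on $X$ is ample.

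Fix a very general $x$ and put $t=\psi(x)$, so that $\varphi$ is regular at $t$. Choose $p\in V_x\cap\Phi$. The connected set $\pi^{-1}(p)$ meets both $\psi^{-1}(t)$ and the strict transform of $\Phi$, and these two are disjoint. So $\psi(\pi^{-1}(p))$ contains an irreducible curve through $t$.

Let $t'$ be a very general point of this curve. It avoids the countably many closed subsets that $t$ was chosen to avoid. Hence $V:=\psi^{-1}(t')$ is a very general smooth fibre, and $\pi(V)=V_{x'}$ for a very general $x'$. We have
$$p\in V_x\cap V_{x'},\qquad V_{x'}\not\subset B(x,r').\tag{5}$$
Indeed, if the second statement failed, the fibres over the curve would sweep out an $(i+1)$-dimensional subvariety of $B(x,r')$ through $x$.

**Step 4: adjunction.** The variety $V_{x'}$ is a component of $B(x',r')$, and the sections in $S_k(x',r')$ vanish along it to order at least $kr'/2$. Take an average of general members and multiply by its lc threshold at the generic point of $V_{x'}$. Then apply the usual tie-breaking with the ample divisor $\Lambda$. We obtain an effective $D_1\sim_{\mathbb Q}\lambda_1\Lambda$ with $\lambda_1\le2d/r'$, such that near this generic point $(X,D_1)$ is lc with a unique lc place $S$, whose centre is $V_{x'}$.

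By (5), some $s\in S_k(x,r')$ does not vanish identically on $V_{x'}$. The divisor $D_2=\frac{2d}{kr'}\operatorname{div}s$ has multiplicity at least $d$ along $V_x$. Put
$$D=D_1+D_2\sim_{\mathbb Q}\lambda\Lambda,\qquad 0<\lambda\le4d/r'\le1.$$
Choose also $F=F_1+F_2$, with $F_1\in|mL|$ and $F_2\in|(m+1)L|$ not passing through $x'$.

Take a log resolution $Y\to W$ of all these data, and write $K_Y+S+\Gamma$ for the pull-back of $K_X+D$. Lemma 5.2 applies to $g\colon S\to V$ for each of the pairs $(X,D)$, $(X,D+F)$ and $(W,\pi^*D)$. By part (a), (T3) applies to $(S,\Gamma_S)\to V$. Let $\Theta$ and $M$ be its discriminant and moduli parts.

Put $\Delta_V=\Delta|_V$, so that $-(K_V+\Delta_V)\sim_{\mathbb Q}L|_V$ is nef and big. Put $G=\Theta_V-\Delta_V$. This is the discriminant attached to $(W,\pi^*D)$. By Lemma 5.2(b) and (T3),
$$G\ge0,\qquad G+M_V\sim_{\mathbb Q}\lambda\Lambda|_V.\tag{6}$$
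Since $M_V$ is the push-forward of a nef divisor, $G\cdot\Lambda^{i-1}\le\lambda n$.

**Step 5: $V$ has few sections.** Let $P\subset V$ be a prime divisor not contracted by $\pi$. We claim that
$$\operatorname{ord}_P\lceil-\Delta_V\rceil\le\operatorname{ord}_P(G+F|_V).$$
If $\pi(P)\not\subset F$, then $L\sim F_2-F_1$ is Cartier at the generic point of $\pi(P)$. So $\operatorname{ord}_P\Delta_V$ is an integer, and the claim follows from $\operatorname{ord}_P\Theta_V\ge0$, which is Lemma 5.2(b) for $(X,D)$. If $\pi(P)\subset F$, then Lemma 5.2(b) for $(X,D+F)$ gives $\operatorname{ord}_P(\Theta_V+F|_V)\ge1$, and the claim follows again.

Contracted divisors have $\Lambda$-degree zero. Using (4) and $r\ge2^{4d}$, we get on $V$
$$(\lceil-\Delta_V\rceil+2H)\cdot\Lambda^{i-1}\le(\lambda+3+2i)n\le(2d+2)2^dr^{d-1}<r^d.$$
The Seshadri constant of $\Lambda|_V$ at $x'$ is at least $1$. So the multiplicity at $x'$ of an effective divisor on $V$ is at most its $\Lambda$-degree. Therefore
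$$h^0(V,\lceil-\Delta_V\rceil+2H)\le N:=r^{d(d-1)}.\tag{7}$$

**Step 6: the contradiction.** On $V$ we have $H^i\ge i!$ and $H^{i-1}\cdot\Lambda\le i!\,n$. Also $in<r^d$. By Siu's criterion [L, 2.2.15], $H-r^{-d}\Lambda$ is big on $V$. Put $\kappa=r^{-d}/\lambda$. Since $d\ge2$,
$$\kappa>r^{b-d-1}\ge r^{3d^22^{d-1}}\ge(4N^3)^{2^i}.\tag{8}$$

Let $\mu\colon V'\to V$ be any sufficiently high log resolution, and let $\Delta_{V'}\le0$ be the crepant pull-back of $\Delta_V$. Then
$$G':=\Theta_{V'}-\Delta_{V'}=\mu^*G+(\mu^*M_V-M_{V'}).$$
This divisor is effective, by (6) and the negativity lemma. Moreover
$$H-\kappa G'\sim_{\mathbb Q}(H-r^{-d}\Lambda)+\kappa M_{V'}$$
is big. So $\kappa G'\le D'$ for some effective $D'\sim_{\mathbb Q}H$ on $V'$.

Apply Corollary 4.2 on $V'$, using (7) and (8). It gives $\operatorname{ord}_EG'<A_{\Delta_V}(E)$ for every prime divisor $E\subset V'$. In other words, all coefficients of $\Theta_{V'}$ are $<1$.

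Each component of $\Gamma_S$ either dominates $V$ or lies over a divisor on some such $V'$. In both cases its coefficient is $<1$. By Lemma 5.2(c) for $(X,D)$, the variety $V_{x'}$ does not meet $\Xi$. But $(X,D)$ is not klt along $V_x\ne V_{x'}$, so $V_x\subset\Xi$. This contradicts (5). $\square$

## 6. Proofs of the main results

Call a change of a klt sub-pair *small* if it can be made to multiply all log discrepancies by factors uniformly as close to $1$ as we wish. Two kinds of change are small, as one sees on a log resolution:

- adding a small multiple of a fixed $\mathbb R$-Cartier divisor;
- adding $1/k$ times a general member of a base point free system, for $k\gg0$.

Our bounds are continuous in $\epsilon$, so we may make finitely many small changes and then pass to the limit. We suppress these factors below.

### Proof of Theorem 1

We may assume that $Z$ is affine. Call $(X,\Delta)$ *log Fano over $Z$* if it is klt, $\Delta\ge0$ is a $\mathbb Q$-divisor, and $-(K_X+\Delta)$ is ample over $Z$.

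Choose such a boundary $\Delta_0$. The log discrepancies of $(1-\eta)B+\eta\Delta_0$ are at least $(1-\eta)A_B$, and they converge pointwise to $A_B$ as $\eta\to0$. A small change makes this boundary rational. So it suffices to treat a log Fano pair $(X,\Delta)$. We use induction on $d$.

**Step 1: reduction to a Mori fibre space.** This reduction is standard, and is also used in [BDY]. Add to $\Delta$ a general effective divisor $\sim_{\mathbb Q}-(K_X+\Delta)$. Pull the result back to a $\mathbb Q$-factorial terminal model of $(X,\Delta)$, and run a $K$-MMP over $Z$.

By (T4) we reach a $\mathbb Q$-factorial terminal Mori fibre space over $Z$. It carries a crepant klt boundary $B^+$ that is big over $Z$, with $K+B^+\sim_{\mathbb Q}0$ over $Z$. Write $B^+\sim_{\mathbb Q}(\text{ample})+G$ with $G\ge0$. Then $(1-\eta)B^+ +\eta G$ is log Fano over $Z$ for small $\eta$.

All these changes are small. So we may assume that $X$ is $\mathbb Q$-factorial and terminal, with a Mori fibre space $g\colon X\to T$ over $Z$ of relative dimension $a\geq1$.

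**Step 2: the bound over $T$.** The generic fibre $X_0$ of $g$ satisfies the hypotheses of Theorem 5.1, with $K=\mathbb C(T)$. Let $m$ be the integer given there. Choose sections $s_0,\dots,s_a$ of $-mK_{X_0}$ such that the $x_j=s_j/s_0$ are algebraically independent over $K$.

Take a crepant log resolution $(W,\Delta_W)$ of $(X,\Delta)$ on which the $x_j$ are morphisms. The push-forward of $\lceil-\Delta_W\rceil$ to $X$ is zero, and the polar divisor of each $x_j$ on $X_0$ is at most $\operatorname{div}s_0$. So the rank in Theorem 3.2 is at most $h^0(X_0,-amK_{X_0})\le N_a$. Since $4N_a^3\le N_a^4=C_a$, we obtain
$$\tau_\Delta(Q)\ge\delta(a,\epsilon)\quad\text{for every prime divisor }Q\text{ over }T\text{ lying over }P.\tag{9}$$
If $a=d$, then $T\to Z$ is birational and we are done.

**Step 3: descent to $T$.** Choose a $\mathbb Q$-divisor $A_T$, ample over $Z$, such that $-(K_X+\Delta)-2g^*A_T$ is ample over $Z$. Add a general effective member of this class to $\Delta$. This is a small change.

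By (T3), on a high model $\mu\colon T'\to T$ we now have $K_{T'}+\Theta_{T'}+M_{T'}\sim_{\mathbb Q}-2\mu^*A_T$. The divisor $M_{T'}+\mu^*A_T$ is nef and big over $Z$. By Kodaira's lemma it is $\mathbb Q$-linearly equivalent to some $G\ge0$ whose addition to $\Theta_{T'}$ is a small change.

Put $\Delta_T=\mu_*(\Theta_{T'}+G)\geq 0$. Then $K_T+\Delta_T\sim_{\mathbb Q}-A_T$, and $(T,\Delta_T)$ is crepant to $(T',\Theta_{T'}+G)$. So it is log Fano over $Z$, and $A_{\Delta_T}(Q)=\tau_\Delta(Q)$ for all $Q$, up to the suppressed factors.

**Step 4: induction.** Every $E$ lying over $P$ lies over some $Q$ as in (9), and multiplicities multiply. By (9) and the induction hypothesis for $(T,\Delta_T)$,
$$\tau_\Delta(P)\ge\delta\big(d-a,\delta(a,\epsilon)\big)\ge\Big(\frac\epsilon{C_aC_{d-a}}\Big)^{2^d}\ge\delta(d,\epsilon).$$
The last inequality holds because $C_aC_{d-a}\le C_{d-1}^2\le C_d$.

**The case $d=2$.** Here Theorem 5.1 is not needed. If $a=1$, the generic fibre is a conic, and we take $m=1$, $N=3$. Theorem 3.2 gives $\epsilon^2/324$, and two such steps give $\epsilon^4/324^3$.

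If $a=2$, the generic fibre is a smooth del Pezzo surface. In degree at least $2$ take $m=1$, so $h^0(-2K)\le28$. In degree $1$ take $m=2$, so $h^0(-4K)=11$. Theorem 3.2 gives $\epsilon^4/(64\cdot28^{10})$, and $64\cdot28^{10}<2\cdot10^{16}$. $\square$

### Proof of Corollary 2

Apply Theorem 1 with $B=0$. A component $E$ of a fibre has $A_0(E)=1$, so $m_E\le1/\delta(d,\epsilon)$. If $K_Z$ is $\mathbb Q$-Cartier, apply Step 3 with $T=Z$. Since $\Delta_Z\ge0$, the log discrepancy on $Z$ of any $P$ is at least $\tau_0(P)\ge\delta(d,\epsilon)$. $\square$

### Proof of Corollary 3

The variety $X$ is of Fano type, and $D$ is semiample by the base point free theorem. Apply Lemma 4.1 to $(X,B)$ and $D$, and then Theorem 1 to $X\times\mathbb A^1\to\mathbb A^1$. This gives $\delta(d,\epsilon)\operatorname{ord}_E(D)\le A_B(E)$ for all $E$, which is the first assertion.

In particular every such $D$ has multiplicity at most $d/\delta(d,\epsilon)$ at a smooth point. Counting conditions at that point gives the volume bound. $\square$

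## 7. The exponent is optimal

We recall the toric example in [C2, §1]. Fix an integer $q\ge1$. Put $u_1=q$, $u_{k+1}=u_k(u_k+1)$ and $u=u_{d+1}>q^{2^d}$. In $\mathbb Z^{d+1}$ put $e=e_1+\dots+e_d$, and consider the primitive vectors
$$v_k=(1+u_k)e_k-qe\quad(k\le d),\qquad v_{d+1}=-e,\qquad v_{d+2}=(u-1)e_{d+1}-qe.$$
The cones generated by $v_{d+2}$ and any $d$ of the other vectors define a toric Mori fibre space $X\to\mathbb A^1$. Its central fibre has multiplicity $u-1\ge q^{2^d}$.

We check that $X$ is $1/q$-lc. Otherwise there is a nonzero lattice point $y=\sum c_jv_j$ with $c_j\ge0$ and $\sum c_j<1/q$. Its coordinates exceed $-1$, so they are nonnegative. Put
$$\ell(y)=\sum_{k\le d}\frac{y_k}{1+u_k}+\frac{y_{d+1}}{u-1}.$$
Then $\ell(y)\ge1/u$. But $\ell(e)=1/q-1/u$, so $\ell(v_j)\le q/u$ for all $j$. Hence $\ell(y)<1/u$, a contradiction.

So the multiplicity can be at least $\epsilon^{-2^d}$ for $\epsilon=1/q$.

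## References

[A] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).

[AI] F. Ambro, A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020).

[B1] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).

[B2] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[B3] C. Birkar, *Singularities on Fano fibrations and beyond*, arXiv:2305.18770.

[BC] C. Birkar, B. Chen, *Singularities on vertical $\epsilon$-log canonical Fano fibrations*, arXiv:2412.09382.

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BDY] P. Bie, P. Du, Z. Yu, *Sharp polynomial upper bounds for anticanonical volumes*, arXiv:2610.10537.

[C1] B. Chen, *Optimal bound for singularities on Fano type fibrations of relative dimension one*, arXiv:2210.08469.

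[C2] B. Chen, *Effective bound for singularities on toric fibrations*, arXiv:2311.00985.

[EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).

[HJL] J. Han, C. Jiang, Y. Luo, *Shokurov's conjecture on conic bundles with canonical singularities*, Forum Math. Sigma 10 (2022).

[HK] J.-M. Hwang, J. Keum, *Seshadri-exceptional foliations*, Math. Ann. 325 (2003).

[J] Jiao, *Boundedness of minimal modifications*, arXiv:2610.05638.

[Ka] Y. Kawamata, *Subadjunction of log canonical divisors II*, Amer. J. Math. 120 (1998).

[KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.

[L] R. Lazarsfeld, *Positivity in algebraic geometry I, II*, Springer, 2004.

[MM] Y. Miyaoka, S. Mori, *A numerical criterion for uniruledness*, Ann. of Math. 124 (1986).

[MP] S. Mori, Yu. Prokhorov, *Multiple fibers of del Pezzo fibrations*, arXiv:0806.3809.

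[Pr] Yu. Prokhorov, *Boundedness of non-birational extremal contractions*, arXiv, January 1999.
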